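\documentclass{amsart}
\usepackage[left=3cm,right=3cm,top=2.5cm,bottom=2.5cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\KK}{\mathbf{K}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\GG}{\mathcal{G}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Frac}{Frac}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{Mthm}{Main Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{notation}[thm]{Notation}

\title{Injective endomorphisms of the affine plane in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every injective polynomial self-map of the plane over an algebraically closed field of characteristic $p$ is a composition of automorphisms and of the map $(x,y)\mapsto(x^p,y)$. This describes the plane Frobenius sandwiches of all degrees, extending Ganong's theorem for degree $p$. It also yields a presentation of the automorphism group of the perfect plane.
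\end{abstract}

\maketitle

\section{Introduction}
\subsection{Main result}
Fix an algebraically closed field $\kk$ of characteristic $p>0$ and put $R=\kk[x,y]$. An endomorphism of the affine plane $\A^2$ is given by a pair $f=(u_1,u_2)$ of elements of $R$. We call it \emph{injective} if it is injective on $\kk$-points. In characteristic zero such a map would be an automorphism. Here there is a further example, the \emph{partial Frobenius map}
\[
\varphi=(x^p,y).
\]

The map $f$ is injective exactly when the polynomial ring $A=\kk[u_1,u_2]$ satisfies
\[
R^q\subset A\subset R
\]
for some power $q$ of $p$, where $R^q=\kk[x^q,y^q]$ (Lemma~\ref{lem:injective}). Such a ring is called a \emph{plane Frobenius sandwich}. The problem of describing these rings was solved by Ganong in 1982 for $q=p$, and it was studied by Daigle for general $q$ (see Section~\ref{previous}). As far as we know, the general case has remained open. We settle it here.

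\begin{Mthm}
Let $\kk$ be an algebraically closed field of characteristic $p>0$. Every injective endomorphism of $\A^2$ is a composition of maps of the following three kinds:
\begin{enumerate}
\item affine automorphisms,
\item triangular automorphisms $(x,y+b(x))$ with $b\in\kk[x]$,
\item the partial Frobenius map $\varphi$.
\end{enumerate}
\end{Mthm}

Thus every sandwich $A$ is the last term of a chain $R=R_0\supset R_1\supset\dots\supset R_e=A$ in which $R_i=\kk[x_i,y_i]$ and $R_{i+1}=\kk[x_i^p,y_i]$ for suitable $x_i,y_i$. A chain of fields with steps of degree $p$ exists for trivial reasons. The point is that the surfaces in between, which a priori could be singular or irrational, can be taken to be planes.

The proof has two parts. By restricting to a generic line of the target, we find a derivation of $R$ that vanishes on $A$ and lowers the degree in $u_1,u_2$. We then show, using MacLane's key polynomials, that a derivation which lowers such a degree function is a multiple of a triangular derivation (Proposition~\ref{prop:derivation}).

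\subsection{Previous results}\label{previous}
For automorphisms, the Main Theorem is the following classical result, which we will use.

\begin{thm}[\cite{J42,vdK53}]\label{jung}
The group $\Aut(\A^2)$ is generated by the affine and the triangular automorphisms.
\end{thm}

The first inseparable case is due to Ganong.

\begin{thm}[\cite{G82}]\label{ganong}
If $A$ is a polynomial ring with $R^p\subsetneq A\subsetneq R$, then $A=\kk[x^p,y]$ in suitable coordinates of $R$.
\end{thm}

Daigle extended this to other ground fields \cite{D93} and investigated sandwiches of higher degree in \cite{D94}. Our argument does not use Theorem~\ref{ganong} and gives a new proof of it.

In characteristic zero, Theorem~\ref{jung} can be deduced from the theorem of Abhyankar and Moh that every line in $\A^2$ is the zero set of a coordinate \cite{AM75}. That theorem fails in characteristic $p$, and it fails already for components of injective maps. For $m>1$ prime to $p$, the first component of
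\[
\big((y^p-x^m)^p-x,\ y^p-x^m\big)
\]
defines one of the non-rectifiable lines of Segre and Nagata \cite{N71}. Following \cite{D15}, a component of an injective endomorphism is called a \emph{$p$-generator}. By the Main Theorem, the $p$-generators are exactly the polynomials obtained from $x$ by repeatedly applying automorphisms of $R$ and the substitution $x\mapsto x^p$.

Proposition~\ref{prop:derivation} should be compared with the following theorem, proved by Rentschler in characteristic zero and by Miyanishi in characteristic $p$.

\begin{thm}[\cite{R68,Mi71}]
Every action of the additive group on $\A^2$ fixes a coordinate.
\end{thm}

This does not apply to our derivation, because in characteristic $p$ a locally nilpotent derivation need not come from an action of the additive group. The study of inseparable maps of surfaces through vector fields is classical, see \cite{RS76}. Lemma~\ref{lem:jacobian} is a form of the classical formula for the conductor of a plane branch, which also underlies the theory of Abhyankar and Moh. We include a proof that is valid in characteristic $p$.

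\subsection{Automorphisms of the perfect plane}
As an application, we describe the group $\GG$ of $\kk$-algebra automorphisms of the perfect closure $\RR=\bigcup_q\kk[x^{1/q},y^{1/q}]$. It contains the group $G=\Aut_\kk(R)$ and the automorphism
\[
\rho\colon x\mapsto y,\quad y\mapsto x^p.
\]
Put $F=\rho^2$ and $R'=\rho(R)=\kk[x^p,y]$, so that $F(R)=R^p$. Let $I\subset G$ be the stabiliser of $R'$.

\begin{lem}\label{lem:fields}
Let $L_0\supset L_1\supset\dots\supset L_r$, $r\geq1$, be function fields of surfaces over $\kk$, each step being purely inseparable of degree $p$. If $L_{i+1}\neq L_{i-1}^p$ for $0<i<r$, then $L_r\not\subset L_0^p$.
\end{lem}
\begin{proof}
As $[L_0:L_0^p]=p^2$, it suffices to show that $L_rL_0^p=L_1$. This is clear for $r=1$. For $r\geq2$, induction gives $L_rL_1^p=L_2$, so $L_rL_0^p=L_2L_0^p$. This field is $L_1$, because $L_2$ and $L_0^p$ are distinct subfields of index $p$ in $L_1$.
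\end{proof}

\begin{prop}
The group $\GG$ is generated by $G$ and $\rho$. It is the amalgamated product of its subgroups $\langle G,F\rangle$ and $\langle I,\rho\rangle$ along $\langle I,F\rangle$.
\end{prop}
\begin{proof}
Let $g\in\GG$. For large $r$, the ring $F^rg(R)$ lies in $R$. Its perfect closure is $\RR$, so it is a sandwich. The Main Theorem gives $F^rg\in\langle G,\rho\rangle$.

Consider the graph whose vertices are the rings $g(R)$, $g\in\GG$, where each ring $B$ is identified with $B^p$, and whose edges are the translates of $\{R,R'\}$. It is connected by what we have just proved. Each of these rings is normal, so $B=\RR\cap\Frac(B)$. Therefore a path without backtracking gives a chain of fields as in Lemma~\ref{lem:fields}, and such a path cannot be closed. So the graph is a tree.

The stabiliser of the vertex $R$ is $\langle G,F\rangle$. The subgroup fixing both ends of the edge $\{R,R'\}$ is $\langle I,F\rangle$, and $\rho$ exchanges the two ends. Hence $\GG$ acts on the barycentric subdivision with a segment as fundamental domain, and the claim follows from \cite[I.4.1]{S80}.
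\end{proof}

\section{Degree functions}
\subsection{Preliminaries}

\begin{lem}\label{lem:injective}
An endomorphism $f=(u_1,u_2)$ is injective if and only if $A=\kk[u_1,u_2]$ contains $R^q$ for some power $q$ of $p$.
\end{lem}
\begin{proof}
If $x^q,y^q\in A$, then $f$ is injective. Conversely, an injective $f$ is dominant of separable degree $1$, so $R^q\subset\Frac(A)$ for some $q$. Let $g\in R$ and write $g^q=s/t$ with $s,t\in A$ coprime. Since $f$ is surjective \cite{A69}, the equation $s=tg^q$ shows that $s$ vanishes at every zero of $t$ in the target plane. So $t$ is constant.
\end{proof}

\begin{defi}
A \emph{degree function} is a map $v\colon\kk(x,y)\to\mathbb{R}\cup\{-\infty\}$ such that $-v$ is a valuation trivial on $\kk$. We call $v$ \emph{admissible} if its value group is cyclic, its residue field is transcendental over $\kk$, and $v(g)>0$ for all $g\in R\setminus\kk$.

A $\kk$-derivation $D$ of $R$ \emph{lowers} $v$ if $v(Dg)<v(g)$ for all non-zero $g\in R$. Taking logarithmic derivatives shows that the same inequality then holds for all non-zero $g\in\kk(x,y)$.
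\end{defi}

\begin{notation}\label{notation}
In the rest of this section, $v$ is an admissible degree function. We choose the coordinates of $R$ so that $v(x)+v(y)$ is minimal and $v(x)\leq v(y)$. We rescale $v$ so that
\[
n:=v(x)\quad\text{and}\quad m:=v(y)
\]
are coprime integers. All values of $v$ are then rational.
\end{notation}

With this choice, $v(y-c)\geq m$ for every $c\in\kk(x)$. Otherwise the leading term $c_0$ of $c$ at infinity would be a monomial of $\kk[x]$ with $v(y-c_0)<m$, contrary to minimality.

On $\kk(x)$, the valuation $-v$ is discrete, with algebraically closed residue field $\kk$. MacLane \cite{M36} showed that every extension to $\kk(x)[y]$ is either inductive or a limit valuation, and that limit valuations have algebraic residue extension. So $-v$ is inductive. We take key polynomials of strictly increasing degrees. By the previous paragraph, $y$ can be taken as the first one. In terms of degrees, MacLane's description reads as follows.

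\begin{lem}[\cite{M36}]\label{lem:keys}
There are monic polynomials $h_1=y,h_2,\dots,h_\ell\in\kk(x)[y]$ with the properties below. Here
\[
N_j=\deg_yh_j,\qquad\delta_j=v(h_j),\qquad\Gamma_j=n\Z+\delta_1\Z+\dots+\delta_j\Z,\qquad n_j=[\Gamma_j:\Gamma_{j-1}],
\]
and $\gamma_j$ is the positive generator of $\Gamma_j$.
\begin{enumerate}
\item For $j<\ell$ we have $n_j\geq2$, $N_{j+1}=n_jN_j$ and $\delta_{j+1}<n_j\delta_j$.
\item Expand $f\in\kk(x)[y]$ as $f=\sum_if_ih_j^i$ with $\deg_yf_i<N_j$. For every real $\beta\leq n_{j-1}\delta_{j-1}$ (every real $\beta$ if $j=1$), the formula
\[
v_{j,\beta}(f)=\max_i\,(v(f_i)+i\beta)
\]
defines a degree function. With $w_j:=v_{j,\delta_j}$ we have $w_\ell=v$, and $w_j=v_{j+1,n_j\delta_j}$ for $j<\ell$.
\item The graded ring of $\kk(x)[y]$ for $w_j$ is $\kk[z,z^{-1},\eta]$, where $z$ has degree $\gamma_{j-1}$ and $\eta$ is the leading form of $h_j$. The leading forms of the non-zero polynomials of $y$-degree less than $N_j$ are the monomials $cz^i$ with $c\in\kk^*$ and $i\in\Z$. For $j<\ell$, the leading form of $h_{j+1}$ is
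\[
\Theta=\eta^{n_j}-\kappa z^d,\qquad\text{where }\kappa\in\kk^*\text{ and }d=\delta_j/\gamma_j.
\]
\end{enumerate}
\end{lem}

Note that $\delta_1=m$, $\Gamma_1=\Z$ and $n_1=n$. By (2), we have $w_1\geq w_2\geq\dots\geq w_\ell=v$ on $\kk(x)[y]$, and $w_j(g)=v(g)$ if $j<\ell$ and $\deg_yg<N_{j+1}$.

\subsection{Estimates}
The key polynomials need not lie in $R$, so the following statement requires proof.

\begin{lem}\label{lem:positive}
We have $\delta_j\geq0$ for all $j$.
\end{lem}
\begin{proof}
By Lemma~\ref{lem:keys}(1), it suffices to treat $j=\ell$. For each $i\geq0$ there is a unique product $H_i=h_1^{i_1}\cdots h_\ell^{i_\ell}$ of $y$-degree $i$ with $i_s<n_s$ for $s<\ell$. By Lemma~\ref{lem:keys}(2), we have $v(\sum b_iH_i)=\max v(b_iH_i)$ for all $b_i\in\kk(x)$.

Fix $N$, and let $V$ be the $\kk(x)$-vector space of polynomials of $y$-degree less than $N$. The $\kk[x]$-lattice $V\cap R$ and the lattice $\{g\in V\mid v(g)<0\}$ at $x=\infty$ define a vector bundle of rank $N$ on $\PP^1$. The second lattice has the basis $x^{-c_i}H_i$, $i<N$, where $c_i$ is the least integer with $nc_i>v(H_i)$. The $H_i$ are monic, so the bundle has degree $-\sum_{i<N}c_i$.

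If $\delta_\ell<0$, then $c_i\to-\infty$, and by Riemann--Roch the bundle has a non-zero section for large $N$. This is a non-zero $g\in R$ with $v(g)<0$, which is impossible.
\end{proof}

\begin{defi}
A \emph{position} is a pair $(j,\beta)$ with $1\leq j\leq\ell$, $\beta$ irrational and $\delta_j<\beta<n_{j-1}\delta_{j-1}$. There is no upper bound if $j=1$. We run through the positions by increasing $j$ and, for fixed $j$, by decreasing $\beta$. At each position, a non-zero $f\in\kk(x)[y]$ has a unique dominant term in its expansion, so that
\[
v_{j,\beta}(f)=e(f)+\mu(f)\beta\qquad\text{with }e(f)\in\Gamma_{j-1},\quad0\leq\mu(f)N_j\leq\deg_yf.
\]
We say that $f$ is \emph{full} at this position if $\mu(f)N_j=\deg_yf$.
\end{defi}

As $\beta$ is irrational, the value $v_{j,\beta}(f)$ determines $e(f)$ and $\mu(f)$, and both are additive on products. If $f$ is full, then $e(f)$ is the value under $v$ of the leading coefficient of $f$ as a polynomial in $y$. Every $f$ is full at $(1,\beta)$ for large $\beta$.

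\begin{lem}\label{lem:monotone}
Let $f\in\kk(x)[y]$ be non-zero.
\begin{enumerate}
\item At every position, $e(f)\leq v(f)$.
\item Suppose that $f\in R$ and $\deg_yf\geq1$. Let $j$ be maximal such that $f$ is full at some position $(j,\beta)$. Then $v(f)\geq\delta_j$. If $j<\ell$, then $e(f)\geq\delta_j$ at all positions $(j+1,\beta')$.
\end{enumerate}
\end{lem}
\begin{proof}
We follow the changes of $\mu(f)$ and $e(f)$. For fixed $j$, the function $\beta\mapsto v_{j,\beta}(f)$ is convex and piecewise linear. When $\beta$ decreases across a corner $\beta_0>\delta_j$, the slope drops from $\mu$ to $\mu'<\mu$, and $e(f)$ increases by $(\mu-\mu')\beta_0\geq\delta_j$.

Now let $\mu$ be the last value of $\mu(f)$ for the index $j<\ell$, and let $\mu'$ be its first value for the index $j+1$. The leading form of $f$ for $w_j$ has degree $\mu$ in $\eta$. The expansion in $h_{j+1}$ shows that this form is divisible by $\Theta^{\mu'}$. Hence $n_j\mu'\leq\mu$. Comparing the two expressions for $w_j(f)$, we see that $e(f)$ increases by $(\mu-n_j\mu')\delta_j$.

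By Lemma~\ref{lem:positive}, $e(f)$ therefore never decreases. At the last positions we have $v(f)=e(f)+\mu(f)\delta_\ell\geq e(f)$. This proves (1).

In (2), we have $e(f)\geq0$ at the position $(j,\beta)$ where $f$ is full. If $j<\ell$, then $f$ is not full at the first positions of index $j+1$. So one of the changes above, of size at least $\delta_j$, has occurred before them. This gives $e(f)\geq\delta_j$ from there on, and $v(f)\geq\delta_j$ by (1). If $j=\ell$, the top term of the expansion of $f$ is $f_rh_\ell^r$ with $r\geq1$ and $f_r\in\kk[x]$. So $v(f)\geq v(f_r)+r\delta_\ell\geq\delta_\ell$.
\end{proof}

We write $\{f,g\}=f_xg_y-f_yg_x$ for the Jacobian determinant, and we put
\[
a_j=-n+\sum_{i<j}(n_i-1)\delta_i\ \in\Gamma_{j-1}.
\]

\begin{lem}\label{lem:jacobian}
If $g\in\kk(x)[y]$ satisfies $\deg_yg<N_j$ and $v(g)=\gamma_{j-1}$, then $v(\{g,h_j\})=v(g)+a_j$.
\end{lem}
\begin{proof}
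We prove the following two statements together, by induction on $j$.
\begin{itemize}
\item[(a)] For all $f,f'\in\kk(x)[y]$ we have $w_j(\{f,f'\})\leq w_j(f)+w_j(f')+a_j-\delta_j$.
\item[(b)] For $g$ as in the lemma, $v(\{g,h_j\})=w_j(\{g,h_j\})=v(g)+a_j$, and the leading form of $\{g,h_j\}$ for $w_j$ is a monomial in $z$.
\end{itemize}
For $j=1$, statement (a) holds because $\partial_x$ and $\partial_y$ lower $w_1$ by at least $n$ and $m$ respectively. In (b), $g\in\kk(x)$ has a simple pole at infinity, so $\{g,y\}=g_x$ has value $0$.

Suppose that (a) and (b) hold for some $j<\ell$. By (a), the bracket induces an alternating biderivation of degree $a_j-\delta_j$ on the graded ring $\kk[z,z^{-1},\eta]$ of $w_j$. By (b), $\{z,\eta\}$ is a non-zero monomial in $z$.

Let $\deg_yg<N_{j+1}$ and $v(g)=\gamma_j$. The leading form of $g$ is homogeneous and has degree less than $n_j$ in $\eta$. Up to a scalar it is therefore a monomial $z^i\eta^{i'}$, and $in_j+i'd=1$. In particular $i'\geq1$. We compute
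\[
\{z^i\eta^{i'},\Theta\}=\{z,\eta\}\,z^{i-1}\eta^{i'-1}\big(in_j\eta^{n_j}+i'd\,\kappa z^d\big).
\]
The last factor is congruent to $\kappa z^d$ modulo $\Theta$, so this expression is not divisible by $\Theta$. It follows that $J=\{g,h_{j+1}\}$ satisfies
\[
w_j(J)=v(g)+n_j\delta_j+a_j-\delta_j=v(g)+a_{j+1},
\]
and that the constant term of its expansion in $h_{j+1}$ attains this value. All other terms have strictly smaller value for $w_{j+1}$ and for $v$. This is (b) for $j+1$.

By the Leibniz rule, it suffices to check (a) for $j+1$ when $\deg_yf<N_{j+1}$ and either $\deg_yf'<N_{j+1}$ or $f'=h_{j+1}$. Both cases follow from (a) for $j$, since $w_{j+1}\leq w_j$ and
\[
a_j-\delta_j=a_{j+1}-n_j\delta_j<a_{j+1}-\delta_{j+1}.\qedhere
\]
\end{proof}

\section{Proof of the Main Theorem}

\begin{prop}\label{prop:derivation}
Let $D$ be a $\kk$-derivation of $R$ that lowers an admissible degree function $v$. Then, in suitable coordinates, $D=P\,\partial_y$ or $D=P\,(\partial_x+b(x)\partial_y)$, with $P\in R$ and $b\in\kk[x]$.
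\end{prop}
\begin{proof}
We use the coordinates of Notation~\ref{notation} and write $D=X\partial_x+Y\partial_y$. Then $v(X)<n\leq m$ and $v(Y)<m$. We may assume that $X\neq0$. By Lemma~\ref{lem:monotone}(1), the leading coefficient of $X$ as a polynomial in $y$ has value less than $n$, so it is a constant. We distinguish two cases.
\begin{itemize}
\item[(I)] If $\deg_yY>\deg_yX$, put $P=Y$, $Q=X$, $D_1=\partial_y$ and $D_2=\partial_x$.
\item[(II)] Otherwise there is $b\in\kk[x]$ with $\deg_y(Y-bX)<\deg_yX$. Put $P=X$, $Q=Y-bX$, $D_1=\partial_x+b\partial_y$ and $D_2=\partial_y$.
\end{itemize}
In both cases $P,Q\in R$ and
\[
D=PD_1+QD_2,\qquad\deg_yQ<\deg_yP,\qquad v(P)<m.
\]
It suffices to show that $Q=0$. Suppose that $Q\neq0$, so that $v(Q)\geq0$ and $\deg_yP\geq1$.

Choose a position $(j,\beta)$ at which $P$ is full, with $j$ maximal. Write $h=h_j$ and $\deg_yP=rN_j$. Lemma~\ref{lem:monotone}(2) gives
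\begin{equation}\label{eq:upper}
\delta_j\leq v(P)<m.
\end{equation}
As $\delta_1=m$, we have $j\geq2$. Hence $n=n_1\geq2$, and $m>n$ because $m$ and $n$ are coprime.

\smallskip
{\bf (a)} We claim that
\begin{equation}\label{eq:lower}
v(D_1g)<v(g)\qquad\text{if }g=h,\text{ or if }g\neq0\text{ and }\deg_yg<N_j.
\end{equation}
We may assume that $D_1g\neq0$. Since $h$ is monic and the coefficients of $D_1,D_2$ lie in $\kk[x]$, both $D_1g$ and $D_2g$ have $y$-degree less than $N_j$. At the position $(j,\beta)$ we therefore have
\[
\mu(PD_1g)=r,\qquad e(PD_1g)=e(P)+v(D_1g)\geq v(D_1g).
\]
On the other hand, $QD_2g$ is zero or satisfies $\mu(QD_2g)=\mu(Q)<r$. So the two summands of $Dg$ have different values for $v_{j,\beta}$. It follows that $\mu(Dg)\leq r$ and $v_{j,\beta}(Dg)\geq v(D_1g)+r\beta$. As $\beta>0$, Lemma~\ref{lem:monotone}(1) yields
\[
v(D_1g)\leq e(Dg)\leq v(Dg)<v(g).
\]

\smallskip
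{\bf (b)} By Lemma~\ref{lem:keys}(3), there is $g$ with $\deg_yg<N_j$ and $v(g)=\gamma_{j-1}$. We have
\[
D_1g\cdot Dh-D_1h\cdot Dg=\pm\,Q\,\{g,h\}.
\]
Since $D$ lowers $v$, Lemma~\ref{lem:jacobian} gives
\begin{equation}\label{eq:wronskian}
v(Q)+a_j<\max\big\{v(D_1g)-v(g)+\delta_j,\ v(D_1h)\big\}.
\end{equation}
The numbers $a_j$, $v(D_1g)-v(g)$ and $v(D_1h)$ lie in $\Gamma_{j-1}\cup\{-\infty\}$. If the first entry is the maximum, then \eqref{eq:lower} gives $a_j<\delta_j-\gamma_{j-1}$. If the second one is, then $a_j+\gamma_{j-1}\leq v(D_1h)<\delta_j$. So in both cases
\begin{equation}\label{eq:gap}
a_j+\gamma_{j-1}<\delta_j.
\end{equation}

\smallskip
{\bf (c)} Put $M=n_2\cdots n_{j-1}$, so that $\gamma_{j-1}=1/M$. By Lemma~\ref{lem:keys}(1), we have $\delta_i\geq\delta_j/(n_i\cdots n_{j-1})$ for $i<j$. A telescoping sum then gives
\[
a_j=a_2+\sum_{i=2}^{j-1}(n_i-1)\delta_i\geq a_2+\Big(1-\frac1M\Big)\delta_j,\qquad\text{where }a_2=nm-n-m\geq1.
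\]
Together with \eqref{eq:upper} and \eqref{eq:gap}, this shows that
\[
Ma_2+1<\delta_j<m.
\]
If $n\geq3$, then $a_2+1=(n-1)(m-1)\geq m$, a contradiction. If $n=2$ and $M\geq2$, then $Ma_2+1\geq2m-3\geq m$, again a contradiction. We are left with
\[
n=2,\qquad j=2,\qquad m-1<\delta_2<m.
\]

\smallskip
{\bf (d)} In this remaining case $v(P)\geq\delta_2>m-1\geq n$. As $v(X)<n$, we are in case (I), and
\[
Dh=Ph_y+Qh_x.
\]
The polynomial $g$ of (b) has $y$-degree at most $1$, so $v(g_y)\leq v(g)-m$. The first entry of the maximum in \eqref{eq:wronskian} is thus negative, and we obtain
\[
v(h_y)>v(Q)+m-2>0.
\]
Take $e(Q)$ and $\mu(Q)$ at a position $(2,\beta')$ with $\beta'$ close to $\delta_2$. Then
\[
w_2(Q)=e(Q)+\mu(Q)\delta_2\leq e(Q)+(r-1)\delta_2.
\]
The numbers $e(Q)$ and $v(h_y)$ are integers, and $e(Q)\leq v(Q)$. So $v(h_y)\geq e(Q)+m-1$. We also have $v(h_x)=w_1(h_x)\leq w_1(h)-2=2m-2$, and the top term of the expansion of $P$ gives $w_2(P)\geq r\delta_2$. Therefore
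\[
w_2(Qh_x)\leq e(Q)+(r-1)\delta_2+2m-2<e(Q)+r\delta_2+m-1\leq w_2(Ph_y).
\]

If $\ell=2$, this gives $v(Dh)=v(P)+v(h_y)>\delta_2$. If $\ell>2$, the strict inequality between the two summands persists at the positions $(3,\beta'')$ with $\beta''$ close to $n_2\delta_2$. At such a position, Lemma~\ref{lem:monotone} gives
\[
v(Dh)\geq e(Dh)=e(P)+v(h_y)>\delta_2.
\]
Both conclusions contradict $v(Dh)<v(h)=\delta_2$. Hence $Q=0$.
\end{proof}

It remains to attach such a derivation to a sandwich.

\begin{lem}\label{lem:line}
Let $A=\kk[u_1,u_2]$ satisfy $R^q\subset A\subsetneq R$ and $A\not\subset R^p$. Then there is a non-zero $\kk$-derivation $D$ of $R$ that vanishes on $A$ and lowers an admissible degree function.
\end{lem}
\begin{proof}
Let $\KK$ be an algebraic closure of a rational function field $\kk(\lambda_1,\lambda_2)$. Define an embedding $\iota\colon A\to\KK[t]$ by $u_1\mapsto t$ and $u_2\mapsto\lambda_1t+\lambda_2$. It extends to $\iota\colon R\to\KK[t^{1/q}]$ by $\iota(g)=\iota(g^q)^{1/q}$. Put $v(g)=\deg_t\iota(g)$. Then $qv(g)$ is the total degree of $g^q$ in $u_1,u_2$, and $u_2/u_1$ has transcendental residue. So $v$ is admissible.

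We first show that $\iota(R)\not\subset\KK[t]$. Suppose that $f\in A$ and $\iota(f)\in\KK[t^p]$. Differentiating gives $\iota(f_{u_1})+\lambda_1\iota(f_{u_2})=0$. As $t$, $\lambda_1t+\lambda_2$ and $\lambda_1$ are algebraically independent over $\kk$, both partial derivatives vanish, so $f\in A^p$. Now take $g\in R\setminus A$, and let $i\geq1$ be minimal with $g^{p^i}\in A$. Then $g^{p^i}\notin A^p$, and hence $\iota(g)\notin\KK[t]$.

So there is $s=t^{1/p^r}$ with $r\geq1$ such that $\iota(R)\subset\KK[s]$ and $\iota(R)\not\subset\KK[s^p]$. The map
\[
\partial\colon R\to\KK[s],\qquad g\mapsto\frac{d}{ds}\iota(g)
\]
is a non-zero derivation, and it vanishes on $A$.

Choose $u\in A\setminus R^p$. Divide the non-zero pair $(u_y,-u_x)$ by its greatest common divisor to obtain a coprime pair $(X,Y)$, and put $D=X\partial_x+Y\partial_y$. From $\partial u=0$ we get $(\partial x,\partial y)=c\,(\iota X,\iota Y)$ for some $c\in\KK(s)^*$. By the chain rule,
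\[
\partial g=c\cdot\iota(Dg)\qquad\text{for all }g\in R.
\]
In particular, $D$ vanishes on $A$.

The polynomials $\iota X$ and $\iota Y$ have no common root in $\KK$. Indeed, such a root would give a common zero of $X$ and $Y$ at which $u_2=\lambda_1u_1+\lambda_2$. But $X$ and $Y$ have only finitely many common zeros, and all of them are defined over $\kk$. It follows that $c\in\KK[s]$. Therefore $\deg_s\iota(Dg)\leq\deg_s\partial g<\deg_s\iota(g)$ for $g\neq0$, so $D$ lowers $v$.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
Let $f=(u_1,u_2)$ be injective and put $A=\kk[u_1,u_2]$. By Lemma~\ref{lem:injective}, $A$ is a sandwich. We argue by induction on the degree $[\Frac(R):\Frac(A)]$. If $A=R$, then $f$ is an automorphism and Theorem~\ref{jung} applies.

Suppose that $A\neq R$. We claim that $A\subset\kk[x'^{\,p},y']$ for some coordinates $x',y'$ of $R$. This is clear if $A\subset R^p$. Otherwise, Lemma~\ref{lem:line} and Proposition~\ref{prop:derivation} provide coordinates in which $A$ is annihilated by $\partial_y$ or by $D_1=\partial_x+b(x)\partial_y$.

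In the first case $A\subset\kk[y^p,x]$. In the second case $A$ is also annihilated by $D_1^p=b^{(p-1)}(x)\,\partial_y$. If the derivative $b^{(p-1)}$ were non-zero, both $\partial_x$ and $\partial_y$ would vanish on $A$, contrary to $A\not\subset R^p$. So $b^{(p-1)}=0$, which means that $b$ is the derivative of some $B\in\kk[x]$. In the coordinates $x'=x$ and $y'=y-B(x)$ we have $D_1=\partial_{x'}$, whose kernel is $\kk[x'^{\,p},y']$. This proves the claim.

Let $\alpha$ be the automorphism $(x',y')$. The claim says that $f=f_1\circ\varphi\circ\alpha$ for some endomorphism $f_1$. Since $\varphi\circ\alpha$ is bijective, $f_1$ is injective. Its degree as a field extension is that of $f$ divided by $p$, so the induction hypothesis applies to it.
\end{proof}

\begin{thebibliography}{vdK53}

\bibitem[AM75]{AM75} S.~S. Abhyankar and T.~T. Moh, \emph{Embeddings of the line in the plane}, J. Reine Angew. Math. \textbf{276} (1975).

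\bibitem[A69]{A69} J.~Ax, \emph{Injective endomorphisms of varieties and schemes}, Pacific J. Math. \textbf{31} (1969).

\bibitem[D93]{D93} D.~Daigle, \emph{Plane Frobenius sandwiches of degree $p$}, Proc. Amer. Math. Soc. \textbf{117} (1993).

\bibitem[D94]{D94} D.~Daigle, \emph{Purely inseparable extensions of $k[X,Y]$}, Proc. Amer. Math. Soc. \textbf{121} (1994).

\bibitem[D15]{D15} D.~Daigle, \emph{Generally rational polynomials in two variables}, Osaka J. Math. \textbf{52} (2015).

\bibitem[G82]{G82} R.~Ganong, \emph{Plane Frobenius sandwiches}, Proc. Amer. Math. Soc. \textbf{84} (1982).

\bibitem[J42]{J42} H.~W.~E. Jung, \emph{\"Uber ganze birationale Transformationen der Ebene}, J. Reine Angew. Math. \textbf{184} (1942).

\bibitem[M36]{M36} S.~MacLane, \emph{A construction for absolute values in polynomial rings}, Trans. Amer. Math. Soc. \textbf{40} (1936).

\bibitem[Mi71]{Mi71} M.~Miyanishi, \emph{$G_a$-action of the affine plane}, Nagoya Math. J. \textbf{41} (1971).

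\bibitem[N71]{N71} M.~Nagata, \emph{A theorem of Gutwirth}, J. Math. Kyoto Univ. \textbf{11} (1971).

\bibitem[R68]{R68} R.~Rentschler, \emph{Op\'erations du groupe additif sur le plan affine}, C. R. Acad. Sci. Paris S\'er. A \textbf{267} (1968).

\bibitem[RS76]{RS76} A.~N. Rudakov and I.~R. Shafarevich, \emph{Inseparable morphisms of algebraic surfaces}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{40} (1976).

\bibitem[S80]{S80} J.-P. Serre, \emph{Trees}, Springer, 1980.

\bibitem[vdK53]{vdK53} W.~van der Kulk, \emph{On polynomial rings in two variables}, Nieuw Arch. Wisk. (3) \textbf{1} (1953).

\end{thebibliography}
\end{document}
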